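\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ntn}[thm]{Notation}
\numberwithin{equation}{section}

\newcommand{\BC}{\mathbb{C}}
\newcommand{\BN}{\mathbb{N}}
\newcommand{\BM}{\mathbb{M}}
\newcommand{\BF}{\mathbb{F}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\CU}{\mathcal{U}}
\newcommand{\KH}{\mathfrak{H}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\os}{\mathrm{os}}
\newcommand{\cb}{\mathrm{cb}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ex}{\operatorname{ex}}
\newcommand{\smnoind}{\smallskip\noindent}

\begin{document}

\title{Operator system preduals and embeddings of exact operator spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every separable exact $C^*$-algebra embeds into a nuclear one. For operator spaces, exactness is invariant under complete isomorphisms, and the corresponding problem asks whether every separable exact operator space is completely isomorphic to a subspace of an exact $C^*$-algebra.

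We give a negative answer. We construct a separable nuclear unital operator system with no completely isomorphic embedding into an exact $C^*$-algebra. It can be identified with the operator system predual, in the sense of Ng and Tan, of the operator system dual of a $c_0$-sum of matrix algebras with a changed weak$^*$-topology. There is also a $1$-exact example that is isometric to $\ell^2$.

We show further that for any $1\le\lambda<\nu$, some separable $\nu$-exact operator space is not completely isomorphic to a $\lambda$-exact one. In particular, an exact operator space need not be completely isomorphic to a $1$-exact one, and there is no universal exact operator space.
\end{abstract}

\maketitle

\section{Introduction}

By Kirchberg's embedding theorem (see \cite{KP}), the separable exact $C^*$-algebras are precisely the separable subalgebras of nuclear $C^*$-algebras. Exactness was carried over to operator spaces by Pisier in \cite{P1} (see also \cite[Chapter 17]{P2}). An operator space is \emph{$\lambda$-exact} if, for every $\epsilon>0$, each of its finite dimensional subspaces is $(\lambda+\epsilon)$-completely isomorphic to a space of matrices. It is \emph{exact} if it is $\lambda$-exact for some $\lambda$. Exact $C^*$-algebras are $1$-exact, so every operator space that is completely isomorphic to a subspace of one of them is exact.

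The isometric theory is well understood. Every separable $1$-exact operator space embeds completely isometrically into a nuclear operator space (see \cite{KW,EOR}), and Lupini \cite{Lu} showed that Oikhberg's noncommutative Gurarij space \cite{Oi} contains all of them. On the other hand, Kirchberg and Wassermann \cite{KW} found a separable nuclear operator system with no unital completely isometric embedding into a nuclear $C^*$-algebra. Similarly, the noncommutative Gurarij space has no completely isometric embedding into an exact $C^*$-algebra (see \cite{Lu}).

These two negative results rest on the $C^*$-envelope and the ternary envelope, which are not preserved by a change to equivalent matrix norms. They therefore do not answer the following questions.
\begin{enumerate}[Q1).]
\item Is every separable exact operator space completely isomorphic to a subspace of an exact $C^*$-algebra? Is this so at least for $1$-exact, or for nuclear, spaces?
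\item Is every separable exact operator space completely isomorphic to a $1$-exact one?
\end{enumerate}
Several neighbouring problems on exactness were settled recently (see, e.g., \cite{Sc,ZD}), but to our knowledge Q1 and Q2 have remained open.

Our first example for Q1 can be described in terms of the duality theory of operator systems. Ng \cite{Ng} introduced the operator system dual $S^\rd$ of an operator system $S$. Ng and Tan \cite{NT} introduced the operator system predual $V_\#$ of a dual operator system $V$, and proved that $S\cong(S^\rd)_\#$ when $S$ is complete and unital, or is a $C^*$-algebra. The matrix norms of $S^\rd$ do not depend on its weak$^*$-topology. One can thus keep the operator system $S^\rd$ fixed, vary the topology, and obtain new operator systems as preduals.

We answer both questions in the negative. More precisely,
\begin{enumerate}[(i).]
\item there is a $c_0$-sum $K$ of matrix algebras such that the predual of $K^\rd$, for a suitable weak$^*$-topology, is a separable nuclear unital operator system that is not completely isomorphic to a subspace of an exact $C^*$-algebra (see Theorem \ref{thm:first});
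\item there is a $1$-exact operator space, isometric to $\ell^2$, that is not completely isomorphic to such a subspace either (see Theorem \ref{thm:first});
\item if $1\le\lambda<\nu$, there is a separable $\nu$-exact operator space that is not completely isomorphic to any $\lambda$-exact operator space (see Theorem \ref{thm:second}).
\end{enumerate}
By (i), Lupini's non-embedding theorem holds for complete isomorphisms (see Corollary \ref{cor:NG}). By (iii), no exact operator space contains completely isomorphic copies of all separable exact ones (see Corollary \ref{cor:univ}).

From \cite{NT} we take the identification of the preduals in Lemma \ref{lem:predual}(c). The norm estimates are proved here, and they use the following earlier ideas. Building a predual of an $\ell^1$-sum along a tree is a noncommutative version of the method of Benyamini and Lindenstrauss \cite{BL}. Testing exactness against finite quotients of a free group is due to Wassermann \cite{Wa}. The splitting of free generators into a row part and a column part is taken from Haagerup and Pisier \cite{HP}. Lemma \ref{lem:variance} is a relative of the inequality of Junge and Pisier \cite{JP} for exact operator spaces.

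Effros, Ozawa and Ruan \cite{EOR} proved that $1$-exact operator spaces are locally reflexive. Statement (iii) shows that this cannot be extended to all exact operator spaces by renorming. We do not decide whether the extension is true.

\section{Preliminaries}

The symbol $\otimes$ stands for the minimal tensor product. For an operator space $X$, we write $\BM_\infty(X):=\bigcup_p\BM_p(X)$, and we use the same symbol for a linear map and for its amplifications. A \emph{complete embedding} is a complete isomorphism onto a subspace. On every matrix algebra, $\tau$ is the normalized trace and $\|a\|_2:=\tau(a^*a)^{1/2}$.

We need three standard facts (see \cite[Chapter 8]{Pa}).
\begin{enumerate}[(F1)]
\item A completely bounded map from a subspace of $X$ into an $\ell^\infty$-sum of matrix algebras extends to $X$ with the same cb-norm.
\item A complete contraction from a unital $C^*$-algebra to $\BM_p$ has the form $V^*\varpi(\cdot)U$, where $\varpi$ is a unital representation and $U,V$ are contractions.
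\item For a complete contraction $\beta:\BM_p\to\BM_q$, there is a unital completely positive map $\Phi:\BM_2\otimes\BM_p\to\BM_2\otimes\BM_q$ with $\Phi(e_{12}\otimes y)=e_{12}\otimes\beta(y)$.
\end{enumerate}

Next, we recall what we use from \cite{NT}, where operator systems need not be unital. Let $X$ be an operator space with a compatible involution and matrix cone. Its envelope $X_\os$ is the complete operator system obtained by evaluating $X$ at all completely positive complete contractions into matrix algebras. For a dual operator system $V$ with predual $V_*$, one sets $V_\#:=(V_*)_\os$. If $S$ is a complete unital operator system or a $C^*$-algebra, then $S^\rd$ is a dual operator system with the same matrix cones and weak$^*$-topology as $S^*$, and
\begin{equation}\label{eqt:NT}
S^\rd\cong(S^*)_\os\quad\text{and}\quad(S^\rd)_\#\cong S
\end{equation}
under completely isometric complete order isomorphisms (see Corollary 3.3 and Theorem 3.9(b) of \cite{NT}).

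\begin{defn}
Let $L:X\to Y$ be a linear map between operator spaces. We denote by $\ex(L)$ the infimum of those $c>0$ such that every finite dimensional subspace $E\subseteq X$ admits a complete contraction $\alpha$ into a matrix algebra with
$$\|L(x)\|\le c\|\alpha(x)\|\qquad(x\in\BM_\infty(E)).$$
We put $\ex(X):=\ex(\id_X)$.
\end{defn}

Thus $X$ is $\lambda$-exact if and only if $\ex(X)\le\lambda$. The definition gives
$$\|L\|_\cb\le\ex(L),\qquad \ex(RLT)\le\|R\|_\cb\ex(L)\|T\|_\cb .$$
It is also standard that $\ex(X\otimes Y)\le\ex(X)\ex(Y)$, and that $\lambda$-exactness passes to subspaces, to finite $\ell^\infty$-sums and to closures of directed unions.

For finite sequences, $h\ell$ denotes $h$ followed by the entry $\ell$, and $I^0:=\{\emptyset\}$.

\begin{lem}\label{lem:colour}
Let $I$ be a non-empty set, $b\in\BN$ and $\chi:I^b\to\{1,\dots,b\}$. There exist $j\in\{1,\dots,b\}$ and $h\in I^{j-1}$ such that for every $\ell\in I$, the sequence $h\ell$ has an extension $s\in I^b$ with $\chi(s)=j$.
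\end{lem}
\begin{proof}
Otherwise, one can choose $\ell_1,\dots,\ell_b$ in turn so that no extension $s$ of $(\ell_1,\dots,\ell_j)$ has $\chi(s)=j$. This leaves no value for $\chi(\ell_1,\dots,\ell_b)$.
\end{proof}

\begin{ntn}\label{ntn:free}
(a) Let $\BF$ be the free group on $g_1,g_2,\dots$. We identify its elements with the left translations in $C^*_r(\BF)\subseteq\CL(\ell^2\BF)$.

\smnoind
(b) As $\BF$ is countable and residually finite, we can fix representations $\pi_k:\BF\to\BM_{m_k}$ ($k\in\BN$) by permutation matrices such that $\tau(\pi_k(g))\to0$ for all $g\ne e$. We also fix a free ultrafilter $\CU$ on $\BN$.

\smnoind
(c) Let $P_i$ and $Q_i$ be the projections onto the closed spans of the reduced words that begin with $g_i$ and with $g_i^{-1}$, respectively. Put $u_i:=P_ig_i$ and $v_i:=g_iQ_i$. Then
\begin{equation}\label{eqt:split}
g_i=u_i+v_i,\qquad{\sum}_iu_iu_i^*\le1,\qquad{\sum}_iv_i^*v_i\le1.
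\end{equation}
\end{ntn}

\begin{lem}\label{lem:Theta}
Let $Y$ be an operator space and $q\in\BN$. Suppose that
$$\Psi=(\Psi_k)_k:Y\to{\bigoplus}^{\ell^\infty}_{k}\BM_{m_k}\otimes\BM_q$$
satisfies $\ex(\Psi)<\infty$. Then there is a linear map $\Theta:\CL(\ell^2\BF)\otimes Y\to\BM_q$ with $\|\Theta\|_\cb\le\ex(\Psi)$ and
\begin{equation}\label{eqt:Theta}
\Theta(g\otimes y)=\lim_{k\to\CU}(\tau\otimes\id)\big((\pi_k(g)^*\otimes1)\Psi_k(y)\big)\qquad(g\in\BF;\ y\in Y).
\end{equation}
\end{lem}
\begin{proof}
Let $E\subseteq Y$ be finite dimensional and $c>\ex(\Psi)$. By (F1), we can write $\Psi_k|_E=\beta_k\circ\alpha$ for all $k$, where $\alpha:E\to\BM_p$ is a complete contraction and each $\beta_k$ is defined on $\BM_p$ with $\|\beta_k\|_\cb\le c$.

The functional $\omega_k:a\otimes a'\mapsto\tau(a^{\mathrm t}a')$ is a state on $\BM_{m_k}\otimes\BM_{m_k}$. Hence
$$\Theta_0(a\otimes z):=\lim_{k\to\CU}(\omega_k\otimes\id)\big(\pi_k(a)\otimes\beta_k(z)\big)$$
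defines a map on $C^*(\BF)\otimes\BM_p$ with cb-norm at most $c$.

Let $J$ be the kernel of $C^*(\BF)\to C^*_r(\BF)$. The states $\tau\circ\pi_k$ converge to the canonical trace, so $\tau(\pi_k(aa^*))\to0$ for $a\in J$. By the Cauchy--Schwarz inequality, $\Theta_0$ vanishes on $J\otimes\BM_p$. It therefore descends to $C^*_r(\BF)\otimes\BM_p$ with the same cb-norm.

Compose this map with $\id\otimes\alpha$ and note that $\pi_k(g)^{\mathrm t}=\pi_k(g)^*$. We see that \eqref{eqt:Theta} defines a map on $C^*_r(\BF)\otimes E$ with cb-norm at most $c$. As $E$ and $c$ are arbitrary, it defines a map on $C^*_r(\BF)\otimes Y$ with cb-norm at most $\ex(\Psi)$. Now apply (F1).
\end{proof}

When $Y$ is a $C^*$-algebra, functionals of this kind can be estimated by second moments in prescribed states.

\begin{lem}\label{lem:variance}
Let $A$ be a unital $C^*$-algebra. Let $\varpi$ be a unital representation of $A$ and $\rho$ a unitary representation of $\BF$ on a Hilbert space $\KH$, with commuting ranges. Suppose that $\xi,\xi'$ lie in the unit ball of $\KH$, and that
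$$f(g\otimes a):=\langle\rho(g)\varpi(a)\xi,\xi'\rangle$$
extends to a bounded functional on $C^*_r(\BF)\otimes A$. Then, for $a_1,\dots,a_n\in A$,
$$\Big|\sum_{i=1}^nf(g_i\otimes a_i)\Big|\le\Big(\sum_{i=1}^n\|\varpi(a_i)\xi\|^2\Big)^{1/2}+\Big(\sum_{i=1}^n\|\varpi(a_i^*)\xi'\|^2\Big)^{1/2}.$$
\end{lem}
\begin{proof}
Let $\Pi$ be the representation of $C^*(\BF)\otimes_{\max}A$ given by $\rho$ and $\varpi$. Let $J$ be the kernel of the quotient map onto $C^*_r(\BF)\otimes A$. The projection $z$ onto $(\Pi(J)\KH)^\perp$ commutes with the range of $\Pi$, and $1-z$ is the strong limit of $\Pi(e_\gamma)$ for an approximate unit $(e_\gamma)$ of $J$. By assumption, $\langle\Pi(\cdot)\xi,\xi'\rangle$ vanishes on $J$. It follows that this functional equals $\langle\Pi(\cdot)z\xi,z\xi'\rangle$.

Replacing $\xi,\xi'$ by $z\xi,z\xi'$ does not increase the right hand side of the asserted inequality. We may thus assume that $\Pi$ is a representation of $C^*_r(\BF)\otimes A$. Extend it to a representation $\tilde\Pi$ of $\CL(\ell^2\BF)\otimes A$ on a larger Hilbert space. Then
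$$f(g_i\otimes a_i)=\big\langle\varpi(a_i)\xi,\tilde\Pi(u_i^*\otimes1)\xi'\big\rangle+\big\langle\tilde\Pi(v_i\otimes1)\xi,\varpi(a_i^*)\xi'\big\rangle .$$
Sum over $i$, and use the Cauchy--Schwarz inequality and \eqref{eqt:split}.
\end{proof}

\section{Operator system preduals associated with trees}

A \emph{tree} is a non-empty countable set of finite sequences that is closed under taking initial segments. For $t\ne\emptyset$, we denote by $t^-$ the sequence $t$ without its last entry.

\begin{ntn}\label{ntn:tree}
Let $\CT$ be a tree with no infinite branch. Suppose that we are given matrix algebras $B_t$ ($t\in\CT$) and unital completely positive maps $\varphi_t:B_{t^-}\to B_t$ ($t\ne\emptyset$).

\smnoind
(a) Let $N$ and $K$ be the $\ell^\infty$-sum and the $c_0$-sum of $(B_t)_{t\in\CT}$, respectively.

\smnoind
(b) For a finite subtree $F\subseteq\CT$, define $P_F:N\to N$ recursively by
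$$(P_Fx)(t):=\begin{cases}x(t)&\text{if }t\in F,\\ \varphi_t\big((P_Fx)(t^-)\big)&\text{if }t\notin F.\end{cases}$$

\smnoind
(c) Let $S$ be the norm closure of $\bigcup_FP_F(N)$.
\end{ntn}

\begin{lem}\label{lem:predual}
(a) $S$ is a separable nuclear unital operator system, and it is $1$-exact.

\smnoind
(b) Restriction is a completely isometric complete order isomorphism from $N_*$ onto $S^*$.

\smnoind
(c) $S^\rd\cong K^\rd$ as operator systems. If $V$ denotes this operator system with the weak$^*$-topology $\sigma(N_*,S)$, then $V_\#\cong S$.
\end{lem}
\begin{proof}
(a) Each $P_F$ factors through $\bigoplus_{t\in F}B_t$ by unital completely positive maps, and its range is completely isometric to this algebra. Moreover, $P_{F'}P_F=P_F$ for $F\subseteq F'$. Hence the ranges increase with $F$, and $\|P_Fx-x\|\to0$ for $x\in S$.

\smnoind
(b) For $x\in\BM_\infty(N)$, the bounded net $(P_Fx)_F$ converges to $x$ in each coordinate, and so in the weak$^*$-topology. Therefore a normal map $N\to\BM_p$ has the same cb-norm as its restriction to $S$, and it is completely positive exactly when the restriction is. It remains to show that each state $f$ on $S$ has a normal extension.

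Write $f(P_Fx)=\sum_{t\in F}\omega_{F,t}(x(t))$, with $\omega_{F,t}$ a positive functional on $B_t$. If $t\in F\subseteq F'$ and $x\in N_+$ is supported at $t$, then $P_Fx\ge x$, and so $P_Fx=P_{F'}P_Fx\ge P_{F'}x$. Thus $\omega_{F,t}$ decreases to a positive functional $\omega_t$ as $F$ grows, and $\sum_t\omega_t(1)\le1$. Define $\omega\in N_*$ by $\omega(x):=\sum_t\omega_t(x(t))$. For $x\in S_+$, we have
$$f(x)=\lim_Ff(P_Fx)\ge\omega(x),$$
so that $f_0:=f-\omega|_S$ is positive.

Let $p_t\in S$ be the central projection of $N$ supported on $t$ and its extensions. For $t\in F$, the map $P_F$ sends the unit of $B_t$ to $p_t-\sum_{s\in F,\,s^-=t}p_s$. Applying $f$ and letting $F$ grow, we obtain
$$f(p_t)-\sum_{s^-=t}f(p_s)=\omega_t(1)=\omega(p_t)-\sum_{s^-=t}\omega(p_s).$$
Hence $f_0(p_t)=\sum_{s^-=t}f_0(p_s)$ for every $t$. If $f_0(p_\emptyset)>0$, this produces an infinite branch. Thus $f_0(1)=0$, and $f=\omega|_S$.

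\smnoind
(c) By part (b), the spaces $S^*$ and $K^*=N_*$ have the same matrix norms and matrix cones. Both claims now follow from \eqref{eqt:NT}.
\end{proof}

The maps $\varphi_t$ affect only the weak$^*$-topology of $V$. We now choose them, using Notation \ref{ntn:free}.

\begin{ntn}\label{ntn:example}
(a) Let $\CT$ consist of $\emptyset$ and all sequences $t=(n,k_1,\dots,k_j)$ in $\BN$ with $0\le j\le n$. Put $B_\emptyset:=\BC$ and
$$B_t:=\BM_{m_{k_1}}\otimes\dots\otimes\BM_{m_{k_j}}\otimes\BM_{2n}.$$
For $a\in\BM_{m_{k_r}}$, we write $a^{[r]}$ for the copy of $a$ in the $r$-th tensor factor.

\smnoind
(b) Consider the isometry $W_{n,k}:\BC^{m_k}\to\BC^{2n}\otimes\BC^{m_k}$ given by
$$W_{n,k}\xi:=(2n)^{-1/2}\sum_{i=1}^n\big(e_i\otimes\xi+e_{n+i}\otimes\pi_k(g_i)\xi\big).$$
Let $\varphi_{(n)}:\BC\to\BM_{2n}$ be the unital map. For $t$ as in part (a) with $j<n$, set
$$\varphi_{tk}(a\otimes y):=a\otimes W_{n,k}^*(y\otimes1)W_{n,k}\otimes1\qquad(y\in\BM_{2n}).$$

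\smnoind
(c) Let $\Gamma$ be the set of pairs $(t,i)$, where $t=(n,k_1,\dots,k_{j-1})$ and $1\le i,j\le n$. For such a pair, define $x_{t,i}\in N$ by
$$x_{t,i}(s):=\begin{cases}1\otimes e_{i,n+i}&\text{if }s=t,\\ (2n)^{-1}\pi_k(g_i)^{[j]}&\text{if $tk$ is an initial segment of $s$},\\ 0&\text{otherwise.}\end{cases}$$

\smnoind
(d) For a maximal sequence $s=(n,k_1,\dots,k_n)$, put $s|j:=(n,k_1,\dots,k_{j-1})$. If $a=(a_{t,i})_{(t,i)\in\Gamma}$ is a family in an operator space, let $\|a\|_s$ be the larger of the norms of the row and of the column formed by the $n^2$ elements $a_{s|j,i}$ ($1\le i,j\le n$).
\end{ntn}

In the rest of this section, $N$, $K$ and $S$ refer to these data. Since
$$W_{n,k}^*(e_{i,n+i}\otimes1)W_{n,k}=(2n)^{-1}\pi_k(g_i),$$
we have $P_Fx_{t,i}=x_{t,i}$ whenever $t\in F$. In particular, $x_{t,i}\in S$.

Let $s\in\CT$ have first entry $n$. Among the pairs $(t,i)$ with $t\ne s$, at most $n^2$ have $x_{t,i}(s)\ne0$, and for these $\|x_{t,i}(s)\|=(2n)^{-1}$. Therefore
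\begin{equation}\label{eqt:row-col}
\sum_{(t,i)\in\Gamma}x_{t,i}(s)^*x_{t,i}(s)\le\frac54,\qquad\sum_{(t,i)\in\Gamma}x_{t,i}(s)x_{t,i}(s)^*\le\frac54 .
\end{equation}
The next lemma shows that no such bound survives when the family is lifted to a $C^*$-algebra along a map $\Psi$ with $\ex(\Psi)<\infty$.

\begin{lem}\label{lem:growth}
Let $A$ be a unital $C^*$-algebra, and let $\Psi:A\to N$ satisfy $\ex(\Psi)\le1$. Suppose that $a=(a_{t,i})$ is a family in $A$ with $\Psi(a_{t,i})=x_{t,i}$. Then
$$\sup\big\{\|a\|_s:s\in\{n\}\times\BN^n\big\}\ge\frac{\sqrt n}{4}\qquad(n\in\BN).$$
\end{lem}
\begin{proof}
Denote the supremum by $c$, which we may assume to be finite. For each $s\in\{n\}\times\BN^n$, use (F2) to write $\Psi(\cdot)(s)=V_s^*\varpi_s(\cdot)U_s$. Put
$$f_s:=\tau(U_s^*\varpi_s(\cdot)U_s)\quad\text{and}\quad f_s':=\tau(V_s^*\varpi_s(\cdot)V_s).$$
These are positive functionals of norm at most one. Hence, for each $s$ there is some $j=\chi(s)\in\{1,\dots,n\}$ with
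\begin{equation}\label{eqt:small}
\sum_{i=1}^n\Big(f_s\big(a_{s|j,i}^*a_{s|j,i}\big)+f_s'\big(a_{s|j,i}a_{s|j,i}^*\big)\Big)\le\frac{2c^2}{n}.
\end{equation}
Lemma \ref{lem:colour} gives $j$ and $t=(n,k_1,\dots,k_{j-1})$ such that each $tk$ has a maximal extension $s(k)$ with $\chi(s(k))=j$.

Let $\KH_k$ be the space of all operators with the same domain and codomain as $U_{s(k)}$. It is a Hilbert space under $\langle\xi,\xi'\rangle:=\tau(\xi'^*\xi)$. We let $A$ act on $\KH_k$ by left multiplication through $\varpi_{s(k)}$, and we let $g\in\BF$ act by right multiplication by $(\pi_k(g)^*)^{[j]}$. These are commuting representations. They induce commuting representations $\varpi$ and $\rho$ on the ultraproduct of the spaces $\KH_k$ along $\CU$.

Let $\xi$ and $\xi'$ be the classes of $(U_{s(k)})_k$ and $(V_{s(k)})_k$. For $g\in\BF$ and $y\in A$, we have
$$f(g\otimes y):=\langle\rho(g)\varpi(y)\xi,\xi'\rangle=\lim_{k\to\CU}\tau\big(\pi_k(g)^*\Psi_k(y)\big).$$
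Here $\Psi_k(y)\in\BM_{m_k}$ is obtained from $\Psi(y)(s(k))$ by applying $\tau$ to all tensor factors other than the $j$-th. The map $(\Psi_k)_k$ is the composition of $\Psi$ with a complete contraction. Thus $f$ is bounded on $C^*_r(\BF)\otimes A$, by Lemma \ref{lem:Theta}.

Since $\Psi_k(a_{t,i})=(2n)^{-1}\pi_k(g_i)$, we have $f(g_i\otimes a_{t,i})=(2n)^{-1}$. Moreover,
$$\|\varpi(y)\xi\|^2=\lim_{k\to\CU}f_{s(k)}(y^*y)\quad\text{and}\quad\|\varpi(y^*)\xi'\|^2=\lim_{k\to\CU}f_{s(k)}'(yy^*).$$
Lemma \ref{lem:variance} and \eqref{eqt:small} now give
$$\frac12=\sum_{i=1}^nf(g_i\otimes a_{t,i})\le\sqrt2\Big(\frac{2c^2}{n}\Big)^{1/2}=\frac{2c}{\sqrt n},$$
as required.
\end{proof}

The same family yields a Hilbertian space. Let $(\varepsilon_{t,i})$ be the canonical basis of $\ell^2(\Gamma)$. By \eqref{eqt:row-col}, there is a contraction $\theta:\ell^2(\Gamma)\to S$ with $\theta(\varepsilon_{t,i})=x_{t,i}/2$. We denote by $Z$ the space $\ell^2(\Gamma)$ with the matrix norms induced by the isometry
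$$\ell^2(\Gamma)\to\mathrm{MIN}(\ell^2(\Gamma))\oplus_\infty S,\qquad z\mapsto(z,\theta(z)).$$
Minimal operator spaces embed into commutative $C^*$-algebras, so $Z$ is $1$-exact.

We can now answer Q1.

\begin{thm}\label{thm:first}
Let $X$ be either the separable nuclear unital operator system $S\cong V_\#$ given by Notation \ref{ntn:example}, or the $1$-exact Hilbertian operator space $Z$.

\smnoind
(a) Let $A$ be a $C^*$-algebra and $Y$ an exact operator space. If $T:X\to A$ and $R:A\to Y$ are completely bounded, then $RT$ is not a complete embedding.

\smnoind
(b) $X$ is not completely isomorphic to a subspace of an exact $C^*$-algebra.
\end{thm}
\begin{proof}
(a) In both cases, there are a complete contraction $\theta_X:X\to N$ and a family $y=(y_{t,i})$ in $X$ such that $\theta_X(y_{t,i})=x_{t,i}$ and $\|y\|_s\le2$ for all maximal $s$. For $X=S$, take the inclusion map and $y_{t,i}=x_{t,i}$, and use \eqref{eqt:row-col}. For $X=Z$, take $\theta$ and $y_{t,i}=2\varepsilon_{t,i}$. In this case we also use that a row or a column of orthonormal vectors has norm one over $\mathrm{MIN}(\ell^2(\Gamma))$.

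Suppose that $RT$ is a complete embedding. We may assume that $A$ is unital, since it is the range of a completely bounded projection on its unitization. By (F1), there is a completely bounded map $Q:Y\to N$ with $QRT=\theta_X$. As $Y$ is exact, the number $c:=\ex(QR)$ is finite, and it is clearly non-zero. Apply Lemma \ref{lem:growth} to $\Psi:=c^{-1}QR$ and $a_{t,i}:=cT(y_{t,i})$. We obtain $2c\|T\|_\cb\ge\sqrt n/4$ for all $n\in\BN$, which is impossible.

\smnoind
(b) Take $Y=A$ and $R=\id_A$ in part (a).
\end{proof}

The AF algebra $K$ and the operator system $S$ have isomorphic operator system duals, and they have the same bidual $N$. So neither of these invariants determines whether an operator system embeds into an exact $C^*$-algebra, even up to complete isomorphism.

Since the noncommutative Gurarij space contains every separable $1$-exact operator space completely isometrically (see \cite{Lu}), we also have the following.

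\begin{cor}\label{cor:NG}
The noncommutative Gurarij space is not completely isomorphic to a subspace of an exact $C^*$-algebra.
\end{cor}

\section{Renorming of exact operator spaces}

Throughout this section, we fix numbers $1\le\lambda<\mu<\nu$ and an integer $n$ such that
\begin{equation}\label{eqt:n}
\frac{2\mu}{\sqrt n}\le1-\frac\mu\nu .
\end{equation}
We will define an operation on operator spaces, again indexed by a tree. It preserves $\nu$-exactness, and it multiplies by $\mu/\lambda$ a lower bound for the norm of any factorization through a $\lambda$-exact space. In order to iterate it, we have to allow small errors in $\|\cdot\|_2$.

\begin{defn}
Let $X$ be an operator space and $C,\eta>0$. A non-empty countable family $(\psi_\ell:X\to\BM_{p_\ell})_{\ell\in I}$ of complete contractions is \emph{$(C,\eta)$-resistant} if there do not exist a $\lambda$-exact operator space $Y$, a linear map $T:X\to Y$ with $\|T\|_\cb\le C$, and complete contractions $R_\ell:Y\to\BM_{p_\ell}$ such that
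$$\|R_\ell T(x)-\psi_\ell(x)\|_2\le\eta\|x\|\qquad(x\in X;\ \ell\in I).$$
\end{defn}

\begin{ntn}
(a) Let $(\delta_i)$ be the canonical basis of $\ell^\infty_n$. Let $H\subseteq\BM_n\oplus\BM_n\oplus\ell^\infty_n$ be the span of the elements
$$c_i:=(e_{i1},0,\delta_i)\quad\text{and}\quad r_i:=(0,e_{1i},\delta_i)\qquad(1\le i\le n).$$
We denote by $\sigma:H\to\ell^\infty_n$ the third coordinate map.

\smnoind
(b) For $k\in\BN$, define $\phi_k:\ell^\infty_n\to\BM_{m_k}$ by $\phi_k(\delta_i):=\pi_k(g_i)/n$.

\smnoind
(c) Let $G\subseteq\CL(\ell^2\BF)$ be the span of $u_1,v_1,\dots,u_n,v_n$. In $G\otimes H$, put
$$\zeta_1:=\sum_{i=1}^ng_i\otimes r_i,\qquad\zeta_2:=\sum_{i=1}^nv_i\otimes(c_i-r_i),\qquad\zeta:=\zeta_1+\zeta_2.$$
\end{ntn}

\begin{lem}\label{lem:H}
(a) $\sigma$ and $\phi_k$ are complete contractions, and $\|\phi_k\sigma\|_\cb\le2/\sqrt n$.

\smnoind
(b) $\|\zeta\|\le1$, $\|\zeta_2\|\le\sqrt n$ and $(\id\otimes\sigma)(\zeta_2)=0$.

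\smnoind
(c) $G$ is $1$-exact.
\end{lem}
\begin{proof}
(a) The first claim is clear. Let $x=\sum_i(a_i\otimes c_i+b_i\otimes r_i)$, where $a_i,b_i$ are scalar matrices. Then
\begin{align*}
\|\phi_k\sigma(x)\|&=\frac1n\Big\|{\sum}_i(a_i+b_i)\otimes\pi_k(g_i)\Big\|\\
&\le\frac1{\sqrt n}\Big(\Big\|{\sum}_ia_i^*a_i\Big\|^{1/2}+\Big\|{\sum}_ib_ib_i^*\Big\|^{1/2}\Big)\le\frac2{\sqrt n}\|x\|.
\end{align*}

\smnoind
(b) We have $\zeta=\sum_i(u_i\otimes r_i+v_i\otimes c_i)$. Its three coordinates are $\sum_iv_i\otimes e_{i1}$, $\sum_iu_i\otimes e_{1i}$ and $\sum_ig_i\otimes\delta_i$, which are contractions by \eqref{eqt:split}. The coordinates of $\zeta_2$ are $\sum_iv_i\otimes e_{i1}$, $-\sum_iv_i\otimes e_{1i}$ and $0$.

\smnoind
(c) The space $G$ lies in $\ell^\infty(\BF)\rtimes_r\BF$, which is nuclear because $\BF$ is an exact group (see \cite[Section 5.1]{BO}).
\end{proof}

\begin{ntn}\label{ntn:step}
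Let $X$ be a separable operator space (not necessarily complete), let $(\psi_\ell:X\to\BM_{p_\ell})_{\ell\in I}$ be a non-empty countable family of complete contractions, and let $b\in\BN$.

\smnoind
(a) Let $X'$ be the vector space of finitely supported families $x=(x_h)$ in $H\otimes X$, indexed by the tree $I^{<b}:=\bigcup_{0\le j<b}I^j$. We denote by $\iota_h:H\otimes X\to X'$ the inclusion of the coordinate $h$.

\smnoind
(b) Put $B_\emptyset:=\BC$ and $B_{h\ell}:=B_h\otimes(\BM_2\otimes\BM_{p_\ell})$. For a complete contraction $\beta:X\to\BM_q$, we write $\tilde\beta(y):=e_{12}\otimes\beta(y)\in\BM_2\otimes\BM_q$.

\smnoind
(c) We define maps $w_h:X'\to\ell^\infty_n\otimes B_h$ recursively, starting from $w_\emptyset:=0$. For $h\in I^{<b}$ and $\beta$ as in part (b), set
$$w_{h,\beta}(x):=w_h(x)+(\sigma\otimes\tilde\beta)(x_h)\ \in\ \ell^\infty_n\otimes B_h\otimes(\BM_2\otimes\BM_q),$$
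and put $w_{h\ell}:=w_{h,\psi_\ell}$. Here and below, identity matrices are inserted in the missing tensor factors.

\smnoind
(d) For $(s,k)\in I^b\times\BN$, put
$$\psi'_{s,k}:=\mu(\phi_k\otimes\id)\circ w_s:X'\to\BM_{m_k}\otimes B_s.$$

\smnoind
(e) For $x\in\BM_\infty(X')$, let $\|x\|$ be the supremum of all the numbers $\|x_h\|$, $\|w_{h,\beta}(x)\|$ and $\|\psi'_{s,k}(x)\|$. Here $\beta$ runs over all complete contractions from $X$ into matrix algebras.
\end{ntn}

Each $w_{h,\beta}(x)$ is a sum of at most $b$ terms of norm at most $\sup_{h'}\|x_{h'}\|$, so the supremum in part (e) is finite. Thus $X'$ is a separable operator space, and $(\psi'_{s,k})$ is a countable family of complete contractions on it. On the range of $\iota_h$, each of these sums has at most one non-zero term. By Lemma \ref{lem:H}(a) and \eqref{eqt:n}, every $\iota_h$ is therefore a complete contraction.

\begin{lem}\label{lem:upper}
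If $X$ is $\nu$-exact, then so is $X'$.
\end{lem}
\begin{proof}
Let $E\subseteq X'$ be finite dimensional and $c>\nu$. There are a finite subtree $F\subseteq I^{<b}$ and a finite dimensional subspace $E_0\subseteq X$ such that every element of $E$ is supported on $F$ and has its coordinates in $H\otimes E_0$. By the assumption and (F1), there is a complete contraction $\alpha_0:X\to\BM_p$ with $\|y\|\le c\|\alpha_0(y)\|$ for $y\in\BM_\infty(E_0)$. The formula
$$\alpha(x):=\bigoplus_{h\in F}\Big((\id\otimes\alpha_0)(x_h)\oplus w_h(x)\oplus w_{h,\alpha_0}(x)\Big)$$
defines a complete contraction from $X'$ into a matrix algebra. Let $x\in\BM_\infty(E)$ with $\|\alpha(x)\|\le1$. We show that $\|x\|\le c$ by estimating the three kinds of terms in Notation \ref{ntn:step}(e).

First, $\|x_h\|\le c$ for all $h$, because $H$ is a space of matrices.

Next, let $h\in F$ and let $\beta:X\to\BM_q$ be a complete contraction. By (F1), there is a complete contraction $\beta_0:\BM_p\to\BM_q$ with $\beta=c\beta_0\alpha_0$ on $E_0$. If $\Phi$ is the map associated with $\beta_0$ by (F3), then
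$$w_{h,\beta}(x)=c\,(\id\otimes\Phi)\big(c^{-1}w_h(x)+(\sigma\otimes\tilde\alpha_0)(x_h)\big).$$
For any operators $w$ and $a$, the function
$$r\mapsto\left\|\begin{pmatrix}rw&a\\0&rw\end{pmatrix}\right\|$$
is convex and even on the real line, and hence non-decreasing for $r\ge0$. It follows that
$$\|w_{h,\beta}(x)\|\le c\|w_{h,\alpha_0}(x)\|\le c.$$
Now suppose that $s\notin F$ has length at most $b$. Let $h$ be its longest initial segment in $F$, and let $\ell$ be the entry of $s$ that follows $h$. Since $x$ is supported on $F$,
\begin{equation}\label{eqt:exit}
w_s(x)=w_{h,\psi_\ell}(x)=w_h(x)+(\sigma\otimes\tilde\psi_\ell)(x_h).
\end{equation}
In particular, $\|w_{s,\beta}(x)\|=\|w_s(x)\|\le c$ for $s\in I^{<b}\setminus F$.

Finally, let $s\in I^b$. By \eqref{eqt:exit}, Lemma \ref{lem:H}(a) and \eqref{eqt:n},
$$\|\psi'_{s,k}(x)\|\le\mu\|w_h(x)\|+\frac{2\mu}{\sqrt n}\|x_h\|\le\mu+\Big(1-\frac\mu\nu\Big)c\le c.$$
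Hence $\|x\|\le c$, and so $\ex(X')\le\nu$.
\end{proof}

\begin{lem}\label{lem:lower}
Suppose that $(\psi_\ell)$ is $(C,\eta)$-resistant and that $b\ge16nC^2/\eta^2$. Then $(\psi'_{s,k})$ is $(\mu C/\lambda,\eta')$-resistant, where $\eta':=\eta/(4n)$.
\end{lem}
\begin{proof}
Assume, on the contrary, that there are a $\lambda$-exact space $Y$, a map $T:X'\to Y$ with $\|T\|_\cb\le\mu C/\lambda$, and complete contractions $R_{s,k}:Y\to\BM_{m_k}\otimes B_s$ such that
\begin{equation}\label{eqt:approx}
\|R_{s,k}T(x)-\psi'_{s,k}(x)\|_2\le\eta'\|x\|\qquad(x\in X').
\end{equation}
For each $s=(\ell_1,\dots,\ell_b)\in I^b$, apply Lemma \ref{lem:Theta} to $(R_{s,k})_k$. This gives a map $\Theta_s:G\otimes Y\to B_s$ with $\|\Theta_s\|_\cb\le\lambda$. Write $s|j:=(\ell_1,\dots,\ell_{j-1})$, and define linear maps $L_{s,j},D_{s,j}:X\to B_s$ by
\begin{align*}
L_{s,j}(y)&:=\Theta_s\big((\id_G\otimes T\iota_{s|j})(\zeta_1\otimes y)\big),\\
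D_{s,j}(y)&:=\Theta_s\big((\id_G\otimes T\iota_{s|j})(\zeta_2\otimes y)\big).
\end{align*}

We begin with $L_{s,j}$. Let the superscript $[j]$ refer to the $j$-th factor $\BM_2\otimes\BM_{p_{\ell_j}}$ of $B_s$. Then
$$\psi'_{s,k}\big(\iota_{s|j}(r_i\otimes y)\big)=\frac\mu n\,\pi_k(g_i)\otimes\tilde\psi_{\ell_j}(y)^{[j]}.$$
The map $a\mapsto(\tau\otimes\id)((\pi_k(g_i)^*\otimes1)a)$ is contractive for $\|\cdot\|_2$. Using \eqref{eqt:Theta} and \eqref{eqt:approx}, and summing over $i$, we get
\begin{equation}\label{eqt:L}
\big\|L_{s,j}(y)-\mu\,\tilde\psi_{\ell_j}(y)^{[j]}\big\|_2\le n\eta'\|y\|=\frac\eta4\|y\|.
\end{equation}

We turn to $D_{s,j}$. Let $y_1,\dots,y_b$ lie in the unit ball of $X$, and let $\epsilon_1,\dots,\epsilon_b\in\{\pm1\}$. By Lemma \ref{lem:H}(b), the element
$$\sum_{j=1}^b\epsilon_j(\id_G\otimes\iota_{s|j})(\zeta_2\otimes y_j)\in G\otimes X'$$
is annihilated by all the maps $\id_G\otimes w_{h,\beta}$ and $\id_G\otimes\psi'_{s',k}$. Its terms occupy distinct coordinates, so its norm is at most $\sqrt n$. Consequently,
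$$\Big\|{\sum}_j\epsilon_jD_{s,j}(y_j)\Big\|\le\lambda\|T\|_\cb\sqrt n\le\mu C\sqrt n.$$
Averaging the square of $\|\cdot\|_2$ over the signs gives $\sum_j\|D_{s,j}(y_j)\|_2^2\le\mu^2C^2n$. As the $y_j$ are arbitrary, there is some $j=\chi(s)$ such that
\begin{equation}\label{eqt:D}
\|D_{s,j}(y)\|_2\le\mu C\sqrt{n/b}\,\|y\|\le\frac{\mu\eta}4\|y\|\qquad(y\in X).
\end{equation}

By Lemma \ref{lem:colour}, there are $j$ and $h\in I^{j-1}$ such that each $h\ell$ has an extension $s(\ell)\in I^b$ with $\chi(s(\ell))=j$. Let $E_\ell:B_{s(\ell)}\to\BM_{p_\ell}$ be the map that applies $\tau$ to all factors other than the $j$-th, and then takes the $(1,2)$-corner. It is a complete contraction satisfying
$$\|E_\ell(a)\|_2\le\sqrt2\|a\|_2\quad\text{and}\quad E_\ell\big(\tilde\psi_\ell(y)^{[j]}\big)=\psi_\ell(y).$$

The space $Y_0:=G\otimes Y$ is $\lambda$-exact, by Lemma \ref{lem:H}(c). Define $T_0:X\to Y_0$ and $R_\ell:Y_0\to\BM_{p_\ell}$ by
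$$T_0(y):=\frac\lambda\mu(\id_G\otimes T\iota_h)(\zeta\otimes y)\quad\text{and}\quad R_\ell:=\lambda^{-1}E_\ell\circ\Theta_{s(\ell)}.$$
Then $\|T_0\|_\cb\le C$, because $\|\zeta\|\le1$, and each $R_\ell$ is a complete contraction. Since $s(\ell)|j=h$, we have
$$R_\ell T_0=\mu^{-1}E_\ell\circ\big(L_{s(\ell),j}+D_{s(\ell),j}\big).$$
Thus \eqref{eqt:L} and \eqref{eqt:D} give
$$\|R_\ell T_0(y)-\psi_\ell(y)\|_2\le\sqrt2\Big(\frac\eta{4\mu}+\frac\eta4\Big)\|y\|\le\eta\|y\|\qquad(y\in X;\ \ell\in I).$$
This contradicts the assumption that $(\psi_\ell)$ is $(C,\eta)$-resistant.
\end{proof}

The two lemmas together answer Q2, with the best possible constants.

\begin{thm}\label{thm:second}
Let $1\le\lambda<\nu$. There is a separable complete $\nu$-exact operator space that is not completely isomorphic to any $\lambda$-exact operator space.
\end{thm}
\begin{proof}
On $X_0:=\BC$, the family consisting of the identity map is $(1/2,1/4)$-resistant. Apply Notation \ref{ntn:step} repeatedly, choosing $b$ at each stage as in Lemma \ref{lem:lower}. By Lemmas \ref{lem:upper} and \ref{lem:lower}, we obtain separable $\nu$-exact operator spaces $X_m$ ($m\in\BN$), each carrying a $(C_m,\eta_m)$-resistant family, where
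$$C_m:=\frac12\Big(\frac\mu\lambda\Big)^m\quad\text{and}\quad\eta_m>0.$$
Let $X$ be the $c_0$-sum of their completions. It is separable and $\nu$-exact.

Suppose that $T$ is a complete isomorphism from $X$ onto a $\lambda$-exact space $Y$, scaled so that $\|T^{-1}\|_\cb\le1$. Let $(\psi_\ell)$ be the resistant family on $X_m$. By (F1), there are complete contractions $R_\ell$ on $Y$ with $R_\ell T|_{X_m}=\psi_\ell$. Hence $\|T\|_\cb>C_m$ for every $m$, which is impossible.
\end{proof}

\begin{cor}\label{cor:univ}
(a) For every $\epsilon>0$, there is a separable $(1+\epsilon)$-exact operator space that has no complete embedding into a nuclear operator space.

\smnoind
(b) For every exact operator space $Y$, there is a separable exact operator space that has no complete embedding into $Y$.
\end{cor}
\begin{proof}
Nuclear operator spaces are $1$-exact, and $\lambda$-exactness passes to subspaces. Apply Theorem \ref{thm:second} with $(\lambda,\nu)=(1,1+\epsilon)$ for part (a), and with any $\lambda\ge\max\{1,\ex(Y)\}$ for part (b).
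\end{proof}

\end{document}
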